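\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ac}{\lambda_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\tr}{tr}

\title{Maximizing Algebraic Connectivity with \(k\) Added Edges:\\
A Constant-Factor Approximation}
\author{Claude}
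\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The augmentation problem for algebraic connectivity asks which \(k\) edges
should be added to a given graph to make its second Laplacian eigenvalue as
large as possible.  The problem is NP-hard.  This paper gives a deterministic
polynomial-time algorithm that adds at most \(k\) edges and attains a constant
fraction of the optimum, for every graph and every \(k\).  Unless
\(\mathrm P=\mathrm{NP}\), the fraction cannot be made arbitrarily close
to~\(1\).
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let \(G\) be a graph with nonnegative rational edge weights on a set \(V\) of
\(n\ge2\) vertices, and let \(L(G)\) be its Laplacian matrix.  The
\emph{algebraic connectivity} \(\ac(G)\) is the second-smallest eigenvalue of
\(L(G)\)~\cite{fiedler}.  It is the rate at which linear consensus dynamics on
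\(G\) converge, and so it is a standard objective in network design.  For a
simple graph \(H\) on \(V\), let \(G+H\) be the weighted graph with Laplacian
\(L(G)+L(H)\).

Zhu, Li, Ren, and Liu~\cite{zhu} recently showed that the best way to place
\(2(n-2)\) edges on \(n\) isolated vertices is to form \(K_{2,n-2}\).  This had
been conjectured by Kolokolnikov~\cite{kolokolnikov}, and other proofs appear
in~\cite{chi,cioaba}.  Their theorem solves one family of instances of the
following design problem, in which both the budget and the existing network
are arbitrary.

\begin{problem}[Maximum algebraic connectivity augmentation]\label{prob:main}
Given \(G\) and an integer \(1\le k\le\binom n2\), find a simple graph \(H\) on
\(V\) with at most \(k\) edges that maximizes \(\ac(G+H)\).  The maximum is
denoted by \(\OPT\).
\end{problem}

Mosk-Aoyama~\cite{mosk} proved that finding the best \(k\) new edges is
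NP-hard.  We show that the problem can always be solved up to a constant
factor.

\begin{theorem}\label{thm:main}
There are an absolute constant \(c>0\) and a deterministic polynomial-time
algorithm that, given \(G\) and \(k\), returns a simple graph \(H\) with at
most \(k\) edges and \(\ac(G+H)\ge c\cdot\OPT\).
\end{theorem}

The loss of a constant factor is unavoidable.

\begin{theorem}\label{thm:hardness}
There is a constant \(c'<1\) such that it is NP-hard to attain
\(c'\cdot\OPT\), even when \(G\) is simple and unweighted.
\end{theorem}

In Mosk-Aoyama's formulation, \(G\) is simple and \(H\) may not repeat an edge
of \(G\).  Discarding repeated edges costs a factor of at most \(2\), and the
proof of Theorem~\ref{thm:hardness} applies to either convention.

\begin{corollary}\label{cor:simple}
The problem of adding at most \(k\) non-edges to a simple graph so as to
maximize its algebraic connectivity has a polynomial-time constant-factor
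approximation.  It has no polynomial-time approximation scheme unless
\(\mathrm P=\mathrm{NP}\).
\end{corollary}

These results determine the order of the best possible guarantee.  They do not
supply a practical method: our constant \(c\) is very small, and the degree of
the polynomial is large.

Ghosh and Boyd~\cite{ghosh} proposed a semidefinite relaxation and a greedy
heuristic for augmentation.  The relaxation can exceed the optimum by a factor
of order \(n\), as a path with \(k=1\) shows.  It can be rounded with constant
loss once \(k\) is a large multiple of \(n\)~\cite{allenzhu}.  For general
\(k\), Kolla, Makarychev, Saberi, and Teng~\cite{kmst} find \(O(k)\) weighted
edges that give algebraic connectivity of order at least \(\OPT^2/\Delta\),
where \(\Delta\) bounds the degrees of the base graph and of the graph of
permitted edges; see~\cite{mps} for a faster method.  Those works allow a
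prescribed set of permitted edges, whereas we use the freedom to join any
pair.  We know of no earlier constant-factor guarantee for
Problem~\ref{prob:main}, even with a budget of \(O(k)\) edges.

The exact budget is the main difficulty, because a single edge can change the
optimum by an arbitrarily large factor.  Section~\ref{sec:tools} restates the
problem as one of gluing terminals and collects the analytic tools.
Section~\ref{sec:anchors} finds the nearly isolated parts of \(G\).  All but
one of them consume an edge of every good solution, which leaves about \(r\)
free edges for some \(r\ge0\).  Section~\ref{sec:structure} shows that the rest
of an optimal solution is described by \(O(r)\) terminals and one measure,
which we call its ground.  Section~\ref{sec:construction} takes a trial ground
and either builds a good solution within the budget or distinguishes the trial
ground from the true one.  Section~\ref{sec:search} uses this alternative to
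search for the ground.  Theorem~\ref{thm:hardness} is proved in
Appendix~\ref{app:hardness}.

\section{Gluings, capacities, and linked measures}\label{sec:tools}

We write \(a\lesssim b\) or \(a=O(b)\) if \(a\le Cb\) for an absolute constant
\(C\).  The median of three numbers is denoted by \(\med\), and
\(\clip(x)=\med(0,x,1)\).

\subsection{Reduction to gluings}

Attach \(n\) new leaves, called \emph{terminals}, to each vertex of \(G\) by
edges of weight \(1\).  Let \(\Omega\) be the vertex set of the resulting
network, let \(c_{xy}\) be its weights, and let \(L\) be its Laplacian.  For
\(f:\Omega\to\R\), put
\[
 E(f)=\sum_{\{x,y\}}c_{xy}\bigl(f(x)-f(y)\bigr)^2,\qquad
 \|f\|^2=\sum_{v\in V}f(v)^2,\qquad
 \Var(f)=\|f-\bar f\|^2,
\]
where \(\bar f\) is the mean of \(f\) on \(V\).  Terminals thus carry no mass.
We write \(\|f\|_U^2\) for the sum of \(f^2\) over \(U\cap V\), and \(E_G\) for
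the quadratic form of \(L(G)\).

\begin{definition}[Gluing]
A \emph{gluing} is a set \(P\) of pairs of terminals.  A function is
\emph{\(P\)-compatible} if it takes equal values on the two members of each
pair.  The \emph{value} \(\val(P)\) is the largest number such that
\(\val(P)\Var(f)\le E(f)\) for every \(P\)-compatible \(f\).
\end{definition}

\begin{lemma}[Gluings and edges]\label{lem:gluing}
The following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Some gluing with at most \(k\) pairs has value at least \(\OPT/2\).
\item From a gluing \(P\) with at most \(k\) pairs, one can compute in
polynomial time a simple graph \(H\) with at most \(k\) edges and
\(\ac(G+H)\ge\val(P)/17\).
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), replace each edge \(uv\) of an optimal solution by a pair of unused
terminals at \(u\) and \(v\).  If \(f\) is compatible, the two pendant edges
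contribute at least \((f(u)-f(v))^2/2\) to \(E(f)\).

For (ii), suppose first that \(k<n\).  Replace each connected component of
\(P\) by a star on the same terminals, and move each terminal to its base
vertex.  After deleting loops, we have a multigraph \(H_0\) with at most \(k\)
edges.  Every function on \(V\) has a compatible extension of energy
\(E_G+E_{H_0}\), so \(\ac(G+H_0)\ge\val(P)\).  Replace each edge \(uv\) of
multiplicity \(q\) by one copy of \(uv\) and \(\lfloor(q-1)/2\rfloor\) walks
\(u,w,v\).  Since \(k<n\), all these walks can be given different middle
vertices \(w\); a walk with \(w\in\{u,v\}\) is a single edge.  The underlying
simple graph \(H\) has at most \(k\) edges, and each lies on at most two of the
walks.  Since \(q\le2+2\lfloor(q-1)/2\rfloor\), we get \(E_{H_0}\le10E_H\).

Now suppose that \(p=\lfloor k/n\rfloor\ge1\).  Let \(d(v)\le n\) be the number
of terminals at \(v\) used by \(P\).  Giving all used terminals the value
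\(\bar f\) shows that
\[
 \val(P)\Var(f)\le E_G(f)+\sum_{v\in V}d(v)\bigl(f(v)-\bar f\bigr)^2.
\]
Run through \(V\) cyclically and give each \(v\) the next
\(\lfloor d(v)/2\rfloor\) vertices as partners.  No vertex is used more than
\(p+1\) times.  Let \(H\) join each vertex to its partners other than itself;
it has at most \(k\) edges.  Comparing \(f(v)\) with \(\bar f\) through each
partner bounds the last sum by \(8E_H(f)+(4p+5)\Var(f)\).  Hence
\(\val(P)\le8\ac(G+H)+9p\).  The graph \(K_{p,n-p}\) also has at most \(k\)
edges, and its algebraic connectivity is \(p\).  The better of these two graphs
has the required property.
\end{proof}

\subsection{Truncation and capacity}

A \emph{measure} is a nonnegative weighting of \(\Omega\).  For a measure
\(\mu\), put
\[
 \mu[f]=\sum_x\mu(x)f(x)^2,\qquad E_\mu(f)=E(f)+\mu[f],\qquad
 \cp_\mu(Y)=\min\{E_\mu(f):f=1\text{ on }Y\}.
\]
A minimizer can be taken with values in \([0,1]\), and we call it the
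\emph{potential} for \(\cp_\mu(Y)\).  Checking one edge at a time gives
\begin{equation}\label{eq:lattice}
 E_\mu(\max(f,g))+E_\mu(\min(f,g))\le E_\mu(f)+E_\mu(g).
\end{equation}
In the same way, the energy of a median of three functions is at most the sum
of their energies.  By \eqref{eq:lattice}, the increasing set function
\(\cp_\mu\) is submodular.  Taking the minimum of two potentials also gives
\begin{equation}\label{eq:subadditive}
 \cp_{\mu+\pi}(Y)\le\cp_\mu(Y)+\cp_\pi(Y).
\end{equation}

The next two lemmas are classical.  The first is Maz'ya's capacitary
inequality~\cite{mazya}, and the second is the ground-state form of Hardy's
inequality.

\begin{lemma}[Dyadic truncation]\label{lem:dyadic}
For \(f\ge0\) and \(j\in\mathbb Z\), put \(f_j=\clip(2^{-j}f-1)\).  Then
\[
 \sum_j4^jE_\mu(f_j)\le E_\mu(f),\qquad
 f^2\le16\sum_j4^j\mathbf 1_{\{f>2^{j+1}\}}.
\]
Consequently, if a measure \(\alpha\) satisfies \(\alpha(Y)\le\cp_\mu(Y)\) for
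all \(Y\), then \(\alpha[f]\le16E_\mu(f)\) for all \(f\).
\end{lemma}

\begin{proof}
The functions \(2^jf_j\) are nonnegative, increase with \(f\), and have sum
\(f\).  This gives the first inequality.  For the second, use the largest \(j\)
with \(2^{j+1}<f(x)\).  The consequence follows by applying both to \(|f|\),
since \(f_j=1\) on \(\{f>2^{j+1}\}\).
\end{proof}

\begin{lemma}[Superharmonic multiplier]\label{lem:hardy}
Let \(h:\Omega\to[0,1]\) satisfy \(h>0\) and \(Lh\ge0\) outside a set \(I\).
If \(f\) vanishes on \(I\), then
\[
 \sum_{x\notin I}f(x)^2\frac{Lh(x)}{h(x)}\le E(f),\qquad E(hf)\le2E(f).
\]
\end{lemma}

\begin{proof}
Expansion gives
\[
 E(hg)=\sum_{\{x,y\}}c_{xy}h(x)h(y)\bigl(g(x)-g(y)\bigr)^2
       +\sum_xg(x)^2h(x)Lh(x).
\]
For the first bound, take \(g=f/h\) outside \(I\) and \(g=0\) on \(I\).  For
the second, take \(g=f\) and use the first bound together with \(h\le1\).
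\end{proof}

\subsection{Linked measures}

\begin{definition}[Linked measure]
A nonzero measure \(\pi\) is \emph{linked} if \(\pi[f-f_\pi]\le E(f)\) for
every \(f\), where \(f_\pi\) is the \(\pi\)-weighted mean of \(f\).
\end{definition}

A linked measure can serve as an electrical ground at no cost in edges: after
subtracting a constant from \(f\), we have \(E_\pi(f)\le2E(f)\).  Every point
mass is linked, and scaling a linked measure down keeps it linked.  The
following lemma adapts the familiar pruning of sparse cuts to energies.

\begin{lemma}[Pruning]\label{lem:pruning}
Given a probability measure \(\sigma\) and a number \(\tau>0\), one can find in
polynomial time one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a function \(u:\Omega\to[0,1]\) with \(E(u)\le20\tau\),
\(\sigma(u=0)\ge0.01\), and \(\sigma(u=1)\ge0.01\);
\item a set \(W\) with \(\sigma(W)\ge0.99\) such that \(\tau\sigma|_W\) is
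linked.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with \(W=\Omega\) and \(u=0\).  We maintain that \(u=1\) outside \(W\)
and that
\[
 E(u)/\tau+\sigma(u>0)\le20\,\sigma(\Omega\setminus W).
\]
If \(\tau\sigma|_W\) is linked, return \(W\).  Otherwise take a violating
function, subtract its median under \(\sigma|_W\), and pass to its positive or
negative part.  This gives \(f\ge0\) with \(E(f)<\tau\sigma|_W[f]\) and
\(\sigma|_W(f>0)\le1/2\).  Put \(a_j=\sigma|_W(f>2^j)\).
Lemma~\ref{lem:dyadic} gives
\[
 \sum_j4^j\bigl(E(f_j)/\tau+a_j\bigr)<20\sum_j4^ja_{j+1},
\]
so \(E(f_j)/\tau+a_j<20a_{j+1}\) for some \(j\).  Delete \(\{f>2^{j+1}\}\) from
\(W\), and replace \(u\) by \(\max(u,f_j)\).  The set \(W\) shrinks, and
\eqref{eq:lattice} preserves the invariant.

Stop and return \(u\) as soon as \(\sigma(\Omega\setminus W)\ge0.01\).  Before
the last step we had \(\sigma(u>0)\le0.2\), and that step added at most
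\(1/2\).  Thus (a) holds.
\end{proof}

\section{Census of the nearly isolated parts}\label{sec:anchors}

We may assume that \(\OPT>0\).  Fix \(\lambda\) with
\(\OPT/4\le\lambda\le\OPT/2\), and put \(\Lambda=\lambda n\); the algorithm
will guess \(\lambda\).  By Lemma~\ref{lem:gluing}, there is a gluing \(P^*\)
with at most \(k\) pairs such that
\begin{equation}\label{eq:optimal}
 \lambda\Var(g)\le E(g)\qquad\text{for every \(P^*\)-compatible }g.
\end{equation}
This gluing is used only in the analysis.

We use two parameters, a large constant \(K\) and a level
\(0<\theta<\lambda\).  We choose \(K\) first, and then take \(\theta/\lambda\)
to be a sufficiently small constant.  \emph{No implied constant depends on
\(K\) or \(\theta\)}, provided that \(K\) exceeds a suitable absolute constant.
Our goal is a gluing with at most \(k\) pairs and value \(\gtrsim\theta\).

\subsection{Anchors and their regions}

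Let \(m\) be counting measure on \(V\), and put
\(Q_z(f)=E_{zm}(f)=E(f)+z\|f\|^2\).  For a set \(F\) of terminals and a
terminal \(t\notin F\), let
\[
 c_z(t\mid F)=\min\{Q_z(f):f(t)=1,\ f=0\text{ on }F\}.
\]
The ratio \(c_\lambda(t\mid F)/c_\theta(t\mid F)\) lies between \(1\) and
\(\lambda/\theta\).  Informally, it is large when \(t\) lies in a part of the
network that is nearly cut off from the rest.

\begin{lemma}[Local search]\label{lem:local-search}
One can find in polynomial time a set \(F\) of terminals such that
\begin{align}
 c_\lambda(i\mid F\setminus\{i\})&\ge Kc_\theta(i\mid F\setminus\{i\})
   &&\text{for }i\in F,\label{eq:inside}\\
 c_\lambda(t\mid F)&\le4Kc_\theta(t\mid F)
   &&\text{for terminals }t\notin F.\label{eq:outside}
\end{align}
\end{lemma}

\begin{proof}
Let \(Z_z(F)\) be the determinant of the matrix of \(Q_z\) with the rows and
columns of \(F\) deleted, and put \(\Phi(F)=(2K)^{-|F|}Z_\theta(F)/Z_\lambda(F)\).
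The Schur complement formula gives \(Z_z(F)=c_z(t\mid F)Z_z(F\cup\{t\})\).
Adding \(t\) therefore multiplies \(\Phi\) by
\(c_\lambda(t\mid F)/(2Kc_\theta(t\mid F))\).  Starting from the empty set, add
or delete a terminal whenever this at least doubles \(\Phi\).  Since
\(\Phi(F)\le(\lambda/\theta)^{n^2}\Phi(\varnothing)\), the process stops after
polynomially many steps, and both inequalities then hold.
\end{proof}

Fix such a set \(F\), and call its members \emph{anchors}.  For \(i\in F\), put
\[
 s_i=c_\lambda(i\mid F\setminus\{i\}),\qquad
 \kappa_i=c_\theta(i\mid F\setminus\{i\}).
\]
We regard \(s\) and \(\kappa\) as measures supported on \(F\), so that
\(\kappa\le s/K\).  Let \(\phi_i^z\) be the minimizer for
\(c_z(i\mid F\setminus\{i\})\), and write \(\phi_i=\phi_i^\theta\).  The maximum
principle gives \(0\le\phi_i^\lambda\le\phi_i\) and \(\sum_i\phi_i\le1\).  In
particular, the regions
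\[
 A_i=\{\phi_i>1/2\}
\]
are disjoint.  Put \(A_I=\bigcup_{i\in I}A_i\) for \(I\subseteq F\), and
\(A=A_F\).  We also use the smaller regions \(B_i=\{\phi_i>5/8\}\) and the
nested cutoffs
\[
 \omega_i=\clip(8\phi_i-4),\qquad
 \psi_i=\clip(8\phi_i-5),\qquad
 \chi_i=\clip(8\phi_i-6).
\]
Thus \(\omega_i\) is supported on \(A_i\) and equals \(1\) on \(B_i\), while
\(\psi_i\) is supported on \(B_i\) and equals \(1\) wherever \(\chi_i>0\).

\begin{lemma}[Anchor estimates]\label{lem:anchor}
The following statements hold for every function \(f\).
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(K\kappa[f]\le s[f]\le2Q_\lambda(f)\).  In particular,
\(\kappa(F)\le2\Lambda/K\).
\item \(\theta\|f\|_A^2\lesssim E_\kappa(f)\).
\item If \(I\subseteq F\) and \(\xi\) is one of \(\omega,\psi,\chi\), then
\[
 E\Bigl(\sum_{i\in I}a_i\xi_i\Bigr)\lesssim\sum_{i\in I}\kappa_ia_i^2,
 \qquad
 E\Bigl(f\sum_{i\in I}\xi_i\Bigr)\lesssim E_\kappa(f).
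\]
\item For every measure \(\pi\) and terminal \(t\),
\(\cp_{\lambda m+s+\pi}(t)\lesssim K\cp_{\theta m+s+\pi}(t)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Among the functions that agree with \(f\) on \(F\), the form \(Q_z\) is
minimized by \(f^z=\sum_if(i)\phi_i^z\).  The minimum is a quadratic form in
\(f|_F\) whose matrix \(S^z\) has nonnegative row sums.  Its diagonal is \(s\)
for \(z=\lambda\) and \(\kappa\) for \(z=\theta\).  For \(j\ne i\), the entry
\(S^z_{ij}\) is minus the value of \(\phi_i^z\) at the base vertex of \(j\).
Hence
\(\sum_{j\ne i}|S^\lambda_{ij}|\le\sum_{j\ne i}|S^\theta_{ij}|\le\kappa_i\),
and
\begin{equation}\label{eq:schur}
 s[f]-\kappa[f]\le Q_\lambda(f^\lambda)\le2s[f],\qquad
 Q_\theta(f^\theta)\le2\kappa[f].
\end{equation}
This proves (i), whose last assertion is the case \(f=1\).

For nonempty \(I\subseteq F\), put \(h_I=1-\max_{i\in I}\phi_i\).  If
\(x\notin F\) and \(i\) attains the maximum at \(x\), then
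\(Lh_I(x)\ge-L\phi_i(x)=\theta m(x)\phi_i(x)\).  On \(F\setminus I\), the
function \(h_I\) takes its largest value \(1\).  Thus \(h_I\) satisfies the
hypotheses of Lemma~\ref{lem:hardy}.  Moreover, \(Lh_F\ge\theta h_F\) on
\(A\cap V\), so \(\theta\|f-f^\theta\|_A^2\le E(f-f^\theta)\).  Together with
\eqref{eq:schur}, this proves (ii).

The first bound in (iii) holds because \(E(\xi_i)\le64\kappa_i\) and each edge
meets at most two regions.  For the same reason, it holds with \(\xi_i\)
replaced by \(\omega_i\xi_i\).  It therefore suffices to prove the second bound
for \(f_0=f-\sum_{i\in I}f(i)\omega_i\), which vanishes on \(I\).  We have
\(\sum_{i\in I}\xi_i=\clip(q-8h_I)\) for some \(q\in\{2,3,4\}\), and so
\[
 f_0\sum_{i\in I}\xi_i=\med(0,\,f_0,\,qf_0-8h_If_0).
\]
By Lemma~\ref{lem:hardy}, this function has energy
\(\lesssim E(f_0)\lesssim E_\kappa(f)\).

For (iv), part (i) and \eqref{eq:subadditive} give
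\(\cp_{\lambda m+s+\pi}(t)\le3\cp_{\lambda m}(t)+\cp_\pi(t)\).  It remains to
show that \(\cp_{\lambda m}(t)\lesssim K(Q_\theta(f)+s[f])\) whenever
\(f(t)=1\).  If \(f^\lambda(t)\ge1/2\), then \eqref{eq:schur} gives
\(\cp_{\lambda m}(t)\le8s[f]\).  Otherwise \(t\notin F\), and
\eqref{eq:outside} gives
\[
 \cp_{\lambda m}(t)\le4Kc_\theta(t\mid F)\le16KQ_\theta(f-f^\lambda)
 \lesssim K\bigl(Q_\theta(f)+s[f]\bigr).\qedhere
\]
\end{proof}

\subsection{The edge budget}

The two-cluster certificate of~\cite{zhu} bounds \(\ac\) by combining two
separated sets with small boundaries.  The same variational argument, applied
to all the regions at once, shows that almost every anchor needs its own pair
of \(P^*\).

\begin{lemma}[Rank count]\label{lem:rank}
No nonzero linear combination of the functions \(\chi_i\) is both
\(P^*\)-compatible and of mean zero.  Consequently \(|F|\le|P^*|+1\le k+1\), and
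all but at most one of the anchors \(i\) can be assigned distinct pairs
\(\{x_i,y_i\}\in P^*\) with \(\psi_i(x_i)=\omega_i(x_i)=1\).
\end{lemma}

\begin{proof}
Such a combination \(g\) would satisfy
\(Q_\lambda(g)\le2E(g)\lesssim\kappa[g]\le2Q_\lambda(g)/K\), by
\eqref{eq:optimal} and Lemma~\ref{lem:anchor}.  This is impossible for large
\(K\).  The matrix with entries \(\chi_i(x)-\chi_i(y)\), indexed by \(i\in F\)
and \(\{x,y\}\in P^*\), therefore has rank at least \(|F|-1\).  A nonzero term
in the expansion of a largest nonzero minor gives the assignment.
\end{proof}

Fix this assignment, and define the remaining budget by
\begin{equation}\label{eq:r}
 r=k+1-|F|\ge0.
\end{equation}

\begin{proposition}[The tight budget]\label{prop:tight}
If \(r=0\), then gluing one anchor to each of the other \(k\) anchors gives
value \(\gtrsim\theta\).
\end{proposition}

\begin{proof}
After subtracting a constant, a compatible function \(f\) vanishes on \(F\).
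By Lemma~\ref{lem:rank}, compatibility with \(P^*\) and vanishing of the mean
form a nonsingular square system on the span of the \(\chi_i\).  Hence some
function \(g=f(1-\sum_i\omega_i)+\sum_ia_i\chi_i\) is \(P^*\)-compatible and has
mean zero.  Since \(g(i)=a_i\), Lemma~\ref{lem:anchor} gives
\[
 Q_\lambda(g)\le2E(g)\lesssim E(f)+\kappa[g]\le E(f)+2Q_\lambda(g)/K.
\]
Thus \(\lambda\|f\|_{V\setminus A}^2\le Q_\lambda(g)\lesssim E(f)\).  Adding
Lemma~\ref{lem:anchor}(ii) gives \(\theta\|f\|^2\lesssim E(f)\).
\end{proof}

From now on we assume that \(r\ge1\).

\section{Structure of an optimal gluing}\label{sec:structure}

The gluing \(P^*\) may have far more than \(r\) pairs.  This section eliminates
the assigned pairs and leaves an inequality that involves few terminals.
Nothing in this section needs to be computed.

\subsection{Eliminating the assigned pairs}

Let \(I\) be a set of assigned anchors.  Call \(g\) \emph{\(I\)-compatible} if
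\(g(x_i)=g(y_i)\) for all \(i\in I\).  Let \(T_I\) be the set of terminals in
the other pairs of \(P^*\), so that \(|T_I|\le2(k-|I|)\).

Consider the map on \(\Omega\) that sends each point of \(B_i\) to \(y_i\), for
\(i\in I\), and fixes all other points.  Every orbit ends in a cycle, possibly
of length one.  Choose one point on each cycle, and let \(\rho_I(x)\) be the
chosen point on the orbit of \(x\).  Then \(\rho_I\) maps terminals to
terminals.  It fixes every point outside \(\bigcup_{i\in I}B_i\), and it is
constant on \(B_i\cup\{y_i\}\) for \(i\in I\).

\begin{lemma}[Compatible modification]\label{lem:modification}
For every function \(f\) and every \(b\in[\min f,\max f]\), there is an
\(I\)-compatible function \(g\) with values in \([\min f,\max f]\) such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item \(g(x)=b\) whenever \(f(\rho_I(x))=b\);
\item \(g=f\) outside \(A_I\), and \(|g-f|\le\omega_i|g(i)-f|\) on \(A_i\) for
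\(i\in I\);
\item \(E(g)\lesssim E_\kappa(f)+\kappa[g]\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(J=\{i\in I:f(\rho_I(i))=b\}\).  For
\(a\in[\min f,\max f]^{I\setminus J}\), put
\[
 g=f+\sum_{j\in J}\omega_j(b-f)+\sum_{i\in I\setminus J}\psi_i(a_i-f).
\]
The values of \(g\) lie in \([\min f,\max f]\), and (ii) holds.
Lemma~\ref{lem:anchor}(iii) gives (iii).

Suppose that \(f(\rho_I(x))=b\).  If \(x\in B_i\) for some \(i\in I\), then
\(i\in J\) and \(\omega_i(x)=1\).  Otherwise \(f(x)=b\), and \(\psi_i(x)=0\)
for all \(i\in I\).  In both cases \(g(x)=b\), which proves (i).  In
particular, \(g(x_j)=g(y_j)=b\) for \(j\in J\).

For \(i\in I\setminus J\), we have \(g(x_i)=a_i\).  The continuous map
\(a\mapsto(g(y_i))_{i\in I\setminus J}\) sends the cube to itself, so it has a
fixed point by Brouwer's theorem.  For this choice of \(a\), the function \(g\)
is \(I\)-compatible.
\end{proof}

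\subsection{The ground}

Inequality \eqref{eq:optimal} controls the distance of a function from its
mean.  We now show that the mean is in turn controlled by a measure that is
linked before any terminals are glued.

\begin{proposition}[Existence of a ground]\label{prop:ground}
There are an absolute constant \(c_*>0\), a linked measure \(\pi^*\) of total
mass \(c_*\Lambda\), and a set \(I\) of assigned anchors with
\(|F\setminus I|\le5\), such that
\begin{equation}\label{eq:ground}
 Q_\lambda(g)\lesssim E_{\pi^*}(g)
\end{equation}
for every \(P^*\)-compatible function \(g\) that is constant on \(T_I\).
\end{proposition}

\begin{proof}
Form a graph on the assigned anchors by joining \(i\) to \(j\) when
\(y_i\in A_j\), and give \(i\) the weight \(|A_i\cap V|\).  Every component has
at most one cycle, and at most two components weigh more than \(n/3\).  Delete
a vertex from the cycle of each such component, if it has one, and root the
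resulting trees.  Then repeatedly delete a lowest vertex whose subtree weighs
more than \(n/3\); this happens at most twice.  Let \(I\) be the set that
remains.  Every component on \(I\) weighs at most \(n/3\).

Let \(\varepsilon\le1/4\) be a small absolute constant, to be fixed below.  Put
\(c_*=\varepsilon/40\), and assume that \(K\ge2/\varepsilon\), so that
\(\kappa(F)\le\varepsilon\Lambda\).  Since
\(\lambda\|g\|^2=\lambda\Var(g)+\Lambda\bar g^2\), it suffices to prove that
\(\Lambda\bar g^2\lesssim E_{\pi^*}(g)\).  We distinguish two cases, according
to whether there is a \(P^*\)-compatible function \(g_0:\Omega\to[0,1]\) with
\begin{equation}\label{eq:g0}
 g_0=0\text{ on }T_I,\qquad \bar g_0\ge1/2,\qquad
 E(g_0)\le\varepsilon\Lambda.
\end{equation}

\smallskip
\noindent\emph{Case 1: no such function exists.}
Then \(T_I\) is nonempty, since otherwise \(g_0=1\) would qualify.  Let
\(\pi^*\) be the point mass of size \(c_*\Lambda\) at some \(t\in T_I\).
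Suppose that a \(P^*\)-compatible function \(f\) vanishes on \(T_I\) and has
\(\bar f=1\) and \(E(f)\le\varepsilon\Lambda\).  By \eqref{eq:optimal}, the
mean of \(|f-1|\) is at most \(\sqrt\varepsilon\), so \(\clip(f)\) satisfies
\eqref{eq:g0}, a contradiction.  By homogeneity,
\(\varepsilon\Lambda(\bar g-g(t))^2\le E(g)\) for every \(g\) as in the
statement.  This gives the required bound.

\smallskip
\noindent\emph{Case 2: such a function exists.}
Put \(e(f)=\varepsilon+E(f)/\Lambda\).  Until \(\varepsilon\) is fixed, implied
constants do not depend on it.  By \eqref{eq:optimal}, we have \(4g_0\ge1\) on
all but \(16\varepsilon n\) vertices.  If \(g:\Omega\to[0,1]\) is
\(I\)-compatible, then \(\min(g,4g_0)\) is \(P^*\)-compatible.  Applying
\eqref{eq:optimal} to this minimum gives
\begin{equation}\label{eq:weak}
 \Var(g)\lesssim e(g)\,n.
\end{equation}

We claim that two \(I\)-compatible functions \(g^0,g^1:\Omega\to[0,1]\) satisfy
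\begin{equation}\label{eq:hybrid}
 |g^1-g^0|\le2\sum_{i\in I}\omega_i
 \quad\text{and}\quad \bar g^1-\bar g^0\ge\frac14
 \qquad\Longrightarrow\qquad e(g^0)+e(g^1)\gtrsim1.
\end{equation}
Indeed, suppose that \(e(g^0)+e(g^1)\) is small.  By \eqref{eq:weak}, both
functions are within \(1/16\) of their means on at least \(0.99n\) vertices.
They differ at those vertices, so \(|A_I\cap V|\ge0.99n\).  Hence some union
\(I'\) of components has weight between \(n/3\) and \(2n/3\).  Put
\(u=2\sum_{i\in I'}\omega_i\).  The function
\[
 g=g^0+\med(-u,\,g^1-g^0,\,u)
\]
equals \(g^1\) on \(A_{I'}\) and \(g^0\) elsewhere.  It is \(I\)-compatible,
because \(y_i\) lies either in a region of the same component as \(i\) or
outside \(A_I\), where \(g^0=g^1\).  We have \(e(g)\lesssim e(g^0)+e(g^1)\) and
\(\Var(g)\gtrsim n\), contrary to \eqref{eq:weak}.  This proves
\eqref{eq:hybrid}.

Let \(\nu\) be the distribution of \(\rho_I(v)\) for a uniformly random
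\(v\in V\).  Suppose that \(f:\Omega\to[0,1]\) has \(\nu(f=b)\ge0.01\) for some
\(b\in\{0,1\}\), and let \(g^b\) be its modification from
Lemma~\ref{lem:modification}.  Then \(e(g^b)\lesssim e(f)\), and \(g^b=b\) on at
least \(0.01n\) vertices.  If \(e(f)\) is small, \eqref{eq:weak} gives
\(|\bar g^b-b|\le1/8\).  Now apply \eqref{eq:hybrid}, first to the pair
\(g^0,g^1\) and then to the pair \(g^0,f\).  We obtain an absolute constant
\(0<\varepsilon_0\le1/2\) such that the following hold for every
\(f:\Omega\to[0,1]\) with \(e(f)\le\varepsilon_0\):
\begin{enumerate}[label=\textup{(\arabic*)}]
\item at least one of \(\nu(f=0)\) and \(\nu(f=1)\) is less than \(0.01\);
\item if \(f\) is \(P^*\)-compatible and \(\bar f\ge1/2\), then
\(\nu(f=0)<0.01\).
\end{enumerate}
Fix \(\varepsilon=\varepsilon_0/2\).

Apply Lemma~\ref{lem:pruning} to \(\nu\) with \(\tau=\varepsilon\Lambda/20\).
Statement (1) excludes outcome (a).  We therefore obtain a set \(W\) with
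\(\nu(W)\ge0.99\) for which \(\pi^*=c_*\Lambda\,\nu|_W/\nu(W)\) is linked.

Finally, let \(g\) be \(P^*\)-compatible, and scale it so that \(\bar g=1\).  If
\(E(g)>\varepsilon\Lambda/4\), the required bound holds.  Otherwise
\(f=\clip(2g-1)\) has \(e(f)\le\varepsilon_0\) and
\(\bar f\ge1-\sqrt\varepsilon\ge1/2\).  Statement (2) gives
\(\nu(g>1/2)\ge0.99\), and hence \(\pi^*[g]\gtrsim\Lambda\).
\end{proof}

We call \(\pi^*\) the \emph{ground}.  The next proposition contains everything
else that we shall need about \(P^*\).

\begin{proposition}[Few terminals suffice]\label{prop:few}
For every \(J\subseteq F\), there is a set \(Y\) of \(O(|J|+r)\) terminals such
that every function \(f\) equal to a constant \(b\) on \(Y\) satisfies
\[
 \lambda\|f\|_{V\setminus A}^2+b^2s(J)\lesssim E_{\kappa+\pi^*}(f).
\]
\end{proposition}

\begin{proof}
At most one region carries more than half of the mass of \(\pi^*\).  Remove its
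anchor, if there is one, from the set \(I\) of Proposition~\ref{prop:ground}.
This only enlarges \(T_I\), so \eqref{eq:ground} still applies, and
\(|T_I|=O(r)\).  For each remaining \(i\in I\), the function \(\omega_i\)
vanishes on at least half of the mass of the linked measure \(\pi^*\).  Hence
\begin{equation}\label{eq:light-region}
 \pi^*[\omega_i]\le2E(\omega_i)\lesssim\kappa_i.
\end{equation}

Put \(Y=\rho_I(T_I\cup J)\).  If \(Y\) is empty, then so is \(J\), and we may
take \(b\) to be any value of \(f\).  Let \(g\) be given by
Lemma~\ref{lem:modification}.  It equals \(b\) on \(T_I\cup J\), so it is
\(P^*\)-compatible and constant on \(T_I\).  Part (ii) of that lemma and
\eqref{eq:light-region} give \(\pi^*[g]\lesssim\pi^*[f]+\kappa[g]\).  Therefore
\[
 Q_\lambda(g)\lesssim E_{\pi^*}(g)
 \lesssim E_{\kappa+\pi^*}(f)+\kappa[g]
 \le E_{\kappa+\pi^*}(f)+\frac2KQ_\lambda(g).
\]
For large \(K\), the last term can be absorbed on the left.  The result follows
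because \(g=f\) outside \(A\) and \(b^2s(J)\le s[g]\le2Q_\lambda(g)\).
\end{proof}

\section{Constructing a gluing from a trial ground}\label{sec:construction}

The algorithm does not know \(\pi^*\), so it works with some other linked
measure \(\pi\).  We arrange that each step either succeeds or produces a
function on which the two measures behave very differently.  Quadratic forms
are extended to vector-valued functions by summing over the coordinates.

\begin{definition}[Witness]
A function \(f:\Omega\to\R^q\) is a \emph{witness} against \(\pi\) if
\(\pi^*[f]>10^7E_\pi(f)\).
\end{definition}

Fix a linked measure \(\pi\).  Let \(y_*\) be a point of \(\Omega\) that
maximizes \(\cp_{\pi^*}(y)\); the algorithm will guess it.  We compute three
functions \(f^{(1)},f^{(2)},f^{(3)}\) and two gluings \(P_1,P_2\).

\subsection{Capacities of single points}

Let \(f^{(1)}\) be the potential for \(\cp_\pi(y_*)\).

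\begin{lemma}[Comparison]\label{lem:comparison}
If \(f^{(1)}\) is not a witness, then
\(\cp_{\mu+\pi^*}(y)\lesssim\cp_{\mu+\pi}(y)\) for every measure \(\mu\) and
every \(y\in\Omega\).
\end{lemma}

\begin{proof}
Put \(\beta=\cp_{\pi^*}(y_*)\).  Testing with \(f^{(1)}\) gives
\(\beta\le10^8\cp_\pi(y_*)\).  Let \(f\) be the potential for
\(e=\cp_{\mu+\pi}(y)\).  If \(e\ge10^{-10}\beta\), then \eqref{eq:subadditive}
and the choice of \(y_*\) give \(\cp_{\mu+\pi^*}(y)\le e+\beta\lesssim e\).

Otherwise \(f(y_*)^2\le e/\cp_\pi(y_*)\le0.01\).  Put \(a=f_{\pi^*}\).  Since
\(\pi^*\) is linked,
\[
 \beta\bigl(f(y_*)-a\bigr)^2\le E_{\pi^*}(f-a)\le2e,
\]
and so \(0\le a\le1/2\).  The function \(\max(f-a,0)/(1-a)\) now shows that
\(\cp_{\mu+\pi^*}(y)\le8e\).
\end{proof}

\subsection{Attaching the anchors}

Each anchor \(i\) receives one pair, which must carry the load \(s_i\) to the
ground.  We choose the attachment points by greedy submodular
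maximization~\cite{nwf} and use the greedy increments as their allowances, as
in Edmonds's description of polymatroids~\cite{edmonds}.

\begin{lemma}[Anchor gluing]\label{lem:attach}
One can compute in polynomial time a function \(f^{(2)}\) and a gluing \(P_1\)
with at most \(|F|+\lceil r/2\rceil-1\) pairs that have the following property.
If neither \(f^{(1)}\) nor \(f^{(2)}\) is a witness, then
\(s[f]\lesssim E_\pi(f)\) for every \(P_1\)-compatible \(f\).
\end{lemma}

\begin{proof}
We may assume that \(F\ne\varnothing\).  Write \(\cp=\cp_{\kappa+\pi}\),
\(\cp^*=\cp_{\kappa+\pi^*}\), and \(p=\lceil r/2\rceil\).  Choose terminals
\(z_1,\dots,z_{p+|F|-1}\) in order, each time maximizing
\(\gamma_l=\cp(\{z_1,\dots,z_l\})\).  Put \(\gamma_0=0\) and
\(\delta_l=\gamma_l-\gamma_{l-1}\).  By submodularity, the increments
\(\delta_l\) are nonincreasing, and \(\sum_{z_l\in Y}\delta_l\le\cp(Y)\) for
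every \(Y\).  Lemma~\ref{lem:dyadic} gives
\begin{equation}\label{eq:allowance}
 \sum_l\delta_lf(z_l)^2\le16E_{\kappa+\pi}(f).
\end{equation}

Number the anchors so that \(s_1\ge s_2\ge\cdots\), and put
\[
 D=\max_{1\le j\le|F|}\frac{s_1+\dots+s_j}{\gamma_{p+j-1}}.
\]
Let \(j\) attain the maximum, put \(l=p+j-1\) and \(Z=\{z_1,\dots,z_l\}\), and
let \(f^{(2)}=v\) be the potential for \(\cp(Z)\).

We first show that \(D\lesssim1\) if neither function is a witness.  The
function \(v\) is orthogonal, for the form \(E_{\kappa+\pi}\), to every function
that vanishes on \(Z\).  Hence every terminal \(y\) satisfies
\[
 (1-v(y))^2\cp(y)\le\cp(Z\cup\{y\})-\cp(Z)\le\delta_l\le\gamma_l/l.
\]
By Lemma~\ref{lem:comparison}, it follows that \(\cp^*(y)\lesssim\gamma_l/l\)
whenever \(v(y)<1/2\).  Take the set \(Y\) of Proposition~\ref{prop:few} for
\(J=\{1,\dots,j\}\).  It has \(O(l)\) members, so
\[
 s_1+\dots+s_j\lesssim\cp^*(Y)
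 \le4E_{\kappa+\pi^*}(v)+\sum_{y\in Y:\,v(y)<1/2}\cp^*(y)
 \lesssim\gamma_l.
\]
The last step uses that \(v\) is not a witness.  Thus \(D\lesssim1\).

We now pack the loads into bins.  The first bin consists of \(z_1,\dots,z_p\),
glued together by \(p-1\) pairs, and has size \(b_1=\gamma_p\).  For \(q\ge2\),
the \(q\)th bin is the terminal \(z_{p+q-1}\) and has size
\(b_q=\delta_{p+q-1}\).  Place the anchors in order, keeping the load of bin
\(q\) at most \(2Db_q\).  Anchor \(i\) always fits into one of the first \(i\)
bins, because
\[
 \sum_{q\le i}\bigl(\text{current load of bin }q+s_i\bigr)
 \le2(s_1+\dots+s_i)\le2D\sum_{q\le i}b_q.
\]
Complete \(P_1\) by gluing each anchor to a terminal of its bin, omitting any
pair whose members coincide.  If \(f\) is \(P_1\)-compatible, then
\eqref{eq:allowance} gives
\[
 s[f]\le32D\,E_{\kappa+\pi}(f)\le32D\,E_\pi(f)+\frac{32D}{K}s[f].
\]
Our bound on \(D\) does not depend on \(K\), so the last term can be absorbed
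when \(K\) is large.
\end{proof}

This is the last requirement on \(K\), which we now fix.

\subsection{Spending the remaining pairs}

The other pairs come from a semidefinite program.  We round it with the
following theorem of Cohen, Nelson, and Woodruff~\cite{cnw}, which builds
on~\cite{bss,kmst}.

\begin{theorem}[Sparsification]\label{thm:sparsify}
Suppose that vectors \(v_e\in\R^d\) satisfy
\(\sum_ev_ev_e^{\mathsf T}\preceq\mathrm{Id}\) and \(\sum_e|v_e|^2\le t\), where
\(t\ge1\).  A deterministic polynomial-time algorithm finds weights
\(a_e\ge0\), of which \(O(t)\) are nonzero, such that
\(\sum_e(a_e-1)v_ev_e^{\mathsf T}\) has operator norm at most \(1/2\).
\end{theorem}

The size of the weights \(a_e\) will not matter, since a compatible function
has no difference across a glued pair.  We therefore charge each pair for its
contribution to \(t\), rather than for its weight.

\begin{lemma}[Residual gluing]\label{lem:residual}
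If \(\theta/\lambda\) is a sufficiently small constant, one can compute in
polynomial time a vector-valued function \(f^{(3)}\) and a gluing \(P_2\) with
at most \(r/2\) pairs that have the following property.  If neither \(f^{(1)}\)
nor \(f^{(3)}\) is a witness, then \(\theta\|f\|^2\lesssim E_{s+\pi}(f)\) for
every \(P_2\)-compatible \(f\).
\end{lemma}

\begin{proof}
Put \(Q=E_{\theta m+s+\pi}\), and write \(\cp=\cp_{\theta m+s+\pi}\).  For a
pair \(e=\{t,t'\}\) of terminals, let
\[
 \ell_e=\max_{f\ne0}\frac{(f(t)-f(t'))^2}{Q(f)}
 \le\frac2{\cp(t)}+\frac2{\cp(t')}.
\]
For weights \(x_e\ge0\), put \(X_x(f)=\sum_ex_e(f(t)-f(t'))^2\).  Call \(x\)
\emph{admissible} if \(\sum_e\ell_ex_e\le\eta r\), where \(\eta\) is a small
absolute constant to be chosen.  Let \(\zeta\) be the largest number such that
\[
 N:=E_{s+\pi}+X_x\succeq\zeta Q
\]
for some admissible \(x\).  Semidefinite programming finds this \(x\).  By
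duality, it also finds a vector-valued function \(f^{(3)}\) such that
\begin{equation}\label{eq:dual}
 Q(f^{(3)})=1,\qquad
 E_{s+\pi}(f^{(3)})+X_{x'}(f^{(3)})\le\zeta
 \quad\text{for every admissible }x'.
\end{equation}

We show that \(\zeta\gtrsim1\) if neither function is a witness.  Take the set
\(Y\) of Proposition~\ref{prop:few} for \(J=\varnothing\), so that
\(|Y|=O(r)\).  For \(t\in Y\), let \(h_t\) be the potential for
\(w_t=\cp_{\lambda m+s+\pi^*}(t)\).  Give each pair \(\{t,t'\}\subseteq Y\) the
weight
\[
 x^*_{\{t,t'\}}=\frac\theta\lambda\cdot\frac{w_tw_{t'}}{\sum_{y\in Y}w_y}.
\]
Lemmas~\ref{lem:comparison} and~\ref{lem:anchor}(iv) give
\(w_t\lesssim K\cp(t)\).  Hence \(\sum_e\ell_ex^*_e\lesssim K(\theta/\lambda)r\),
and \(x^*\) is admissible once \(\theta/\lambda\) is small enough in terms of
\(K\) and \(\eta\).

Given a function \(f\), let \(b\) be its \(w\)-weighted mean on \(Y\), and put
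\(u=\max_{t\in Y}|f(t)-b|h_t\).  If \(Y\) is empty, take \(b=0\) and \(u=0\).
By \eqref{eq:lattice},
\[
 E_{\lambda m+s+\pi^*}(u)\le\sum_{t\in Y}w_t(f(t)-b)^2
 =\frac\lambda\theta X_{x^*}(f).
\]
The function \(f-\med(-u,f-b,u)\) equals \(b\) on \(Y\), differs from \(f\) by
at most \(u\), and has energy \(\lesssim E(f)+E(u)\).  Applying
Proposition~\ref{prop:few} to it gives
\[
 \lambda\|f\|_{V\setminus A}^2\lesssim
 E_{s+\pi^*}(f)+\frac\lambda\theta X_{x^*}(f).
\]
Multiply by \(\theta/\lambda\) and add Lemma~\ref{lem:anchor}(ii).  The result
is
\begin{equation}\label{eq:fractional}
 \theta\|f\|^2\lesssim E_{s+\pi^*}(f)+X_{x^*}(f).
\end{equation}
Sum \eqref{eq:fractional} over the coordinates of \(f^{(3)}\).  Since
\(f^{(3)}\) is not a witness, we may replace \(\pi^*\) by \(\pi\) on the right.
Then \eqref{eq:dual} gives \(\zeta\ge\zeta_0\) for an absolute constant
\(\zeta_0>0\), which does not depend on \(\eta\).

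If \(\zeta<\zeta_0\), the algorithm returns \(P_2=\varnothing\).  Otherwise,
identifying forms with their matrices, we have \(X_x\preceq N\) and
\(\tr(N^{-1}X_x)\le\eta r/\zeta_0\).  We find a form \(\widetilde X\), supported
on few pairs, such that
\[
 X_x\preceq\widetilde X+N/2.
\]
If \(\eta r/\zeta_0\le1/2\), take \(\widetilde X=0\).  If not, apply
Theorem~\ref{thm:sparsify} to the rank-one terms of \(N^{-1/2}X_xN^{-1/2}\).
In both cases the support \(P_2\) of \(\widetilde X\) has \(O(\eta r)\) pairs,
and we choose \(\eta\) so that this is at most \(r/2\).  A \(P_2\)-compatible
function has \(\widetilde X(f)=0\).  Hence \(X_x(f)\le N(f)/2\), and
\(\zeta_0Q(f)\le N(f)\le2E_{s+\pi}(f)\).
\end{proof}

The two gluings together meet the budget.

\begin{proposition}[A solution or a witness]\label{prop:alternative}
The gluing \(P=P_1\cup P_2\) has at most \(k\) pairs.  If none of
\(f^{(1)},f^{(2)},f^{(3)}\) is a witness against \(\pi\), then
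\(\val(P)\gtrsim\theta\).
\end{proposition}

\begin{proof}
By \eqref{eq:r}, the number of pairs is at most
\(|F|+\lceil r/2\rceil-1+\lfloor r/2\rfloor=k\).  Let \(f\) be
\(P\)-compatible, and subtract a constant so that \(f_\pi=0\).
Lemmas~\ref{lem:residual} and~\ref{lem:attach}, and the fact that \(\pi\) is
linked, give
\[
 \theta\Var(f)\le\theta\|f\|^2\lesssim E_{s+\pi}(f)
 \lesssim E_\pi(f)\le2E(f).\qedhere
\]
\end{proof}

\section{Searching for the ground}\label{sec:search}

It remains to find a trial ground that produces no witness.  We use
multiplicative weights with the usual relative-entropy analysis~\cite{ahk}.
The algorithm cannot recognize a witness, so it tries every candidate.  There
are only three candidates at each step, and logarithmically many steps suffice.

Let \(\nu^*=\pi^*/(c_*\Lambda)\), a probability measure.  Since \(\pi^*\) is
linked, every vector-valued function satisfies
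\begin{equation}\label{eq:concentration}
 \nu^*[f-f_{\nu^*}]\le\frac{E(f)}{c_*\Lambda}.
\end{equation}

\begin{lemma}[One search step]\label{lem:step}
Given \(y_*\) and a probability measure \(\sigma\), one can compute in
polynomial time a gluing with at most \(k\) pairs and at most three subsets of
\(\Omega\) with the following property.  Either the gluing has value
\(\gtrsim\theta\), or one of the subsets \(U\) satisfies
\begin{equation}\label{eq:progress}
 \sigma(U)\le0.99,\qquad \nu^*(U)\ge0.999.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:pruning} with \(\tau=10^{-5}c_*\Lambda\).  In outcome (a),
return the empty gluing and the sets \(\{u>0\}\) and \(\{u<1\}\).  Both have
\(\sigma\)-measure at most \(0.99\).  By \eqref{eq:concentration}, the variance
of \(u\) under \(\nu^*\) is at most \(1/5000\).  Hence \(\nu^*(u=0)\) and
\(\nu^*(u=1)\) cannot both exceed \(0.001\), and one of the two sets satisfies
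\eqref{eq:progress}.

In outcome (b), run the construction of Section~\ref{sec:construction} with
\(\pi=\tau\sigma|_W\).  Return its gluing and, for each of its three functions
\(f\), the set
\[
 U=\{x:|f(x)|^2>4e/\tau\},\qquad e=E_\pi(f).
\]
Markov's inequality gives \(\sigma(U)\le1/4+0.01\).  By
Proposition~\ref{prop:alternative}, we may assume that one of the functions is
a witness.  For that function, \eqref{eq:concentration} gives
\[
 |f_{\nu^*}|^2>\frac{(10^7-1)e}{c_*\Lambda}\ge\frac{16e}{\tau}.
\]
Every \(x\notin U\) therefore has \(|f(x)-f_{\nu^*}|\ge|f_{\nu^*}|/2\).
Chebyshev's inequality and \eqref{eq:concentration} give
\(\nu^*(\Omega\setminus U)\le4/(10^7-1)\), so \eqref{eq:progress} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If \(\OPT=0\), any output is correct.  Otherwise \(\OPT\) lies between
\(w/n^2\) and \(\tr L(G)+2k\), where \(w\) is the smallest of \(1\) and the
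positive weights of \(G\).  Thus polynomially many powers of two include a
valid choice of \(\lambda\), and we try them all.

For each choice, compute the anchors.  Discard the choice if \(|F|>k+1\).  If
\(|F|=k+1\), record the gluing of Proposition~\ref{prop:tight}.  Otherwise, for
every choice of \(y_*\in\Omega\), explore the following tree of probability
measures.  Its root is the uniform measure on \(\Omega\).  At a node
\(\sigma\), run Lemma~\ref{lem:step} and record the gluing.  For each returned
set \(U\), create a child \(\sigma'\) by doubling \(\sigma\) on \(U\) and
normalizing.  Stop at depth \(\lceil250\ln|\Omega|\rceil+1\).  Every node has at
most three children, so the tree has polynomial size.

Suppose that \(\lambda\) and \(y_*\) are correct.  The relative entropy
\(\mathcal D(\sigma)=\sum_x\nu^*(x)\ln(\nu^*(x)/\sigma(x))\) is nonnegative,
and it is at most \(\ln|\Omega|\) at the root.  If \(U\) satisfies
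\eqref{eq:progress}, then
\[
 \mathcal D(\sigma')\le\mathcal D(\sigma)-0.999\ln2+\ln1.99
 <\mathcal D(\sigma)-\frac1{250}.
\]
This cannot happen at every step of a path from the root to the last level.
By Lemma~\ref{lem:step}, some recorded gluing therefore has value
\(\gtrsim\theta\).

Convert all recorded gluings by Lemma~\ref{lem:gluing}(ii), and return the best
resulting graph.  Since \(\theta/\lambda\) is an absolute constant and
\(\lambda\ge\OPT/4\), its algebraic connectivity is at least a constant multiple
of \(\OPT\).

Finally, the semidefinite program needs to be solved only to within a small
constant additive error in \(\zeta\).  Sparsification and the comparison of
eigenvalues need only constant relative accuracy.  All other steps are rational
linear algebra on numbers of polynomial length.  Hence the algorithm runs in
polynomial time.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

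For every network and every edge budget, a constant fraction of the largest
attainable algebraic connectivity can be reached in polynomial time without
exceeding the budget.  The proof accounts for the edges in two ways.  Edges
that attach nearly isolated parts are counted exactly, by a rank argument.  The
number of the remaining edges can be reduced by any constant factor at the cost
of a constant factor in the eigenvalue, and this saving pays for the rounding.

The best possible constant is not determined here.  Nor do we treat the
variant in which the new edges must come from a prescribed list, since both
gluings of Section~\ref{sec:construction} use pairs that an optimal solution
need not contain.

\appendix

\section{Hardness of approximation}\label{app:hardness}

We use the following theorem of Berman and Karpinski~\cite{bk}.  There is a
constant \(\gamma>0\) such that, given a cubic graph \(\Gamma\) and a positive
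integer \(a\), it is NP-hard to distinguish between \(\alpha(\Gamma)\ge a\) and
\(\alpha(\Gamma)\le(1-\gamma)a\).  Here \(\alpha\) denotes the independence
number.

\begin{proof}[Proof of Theorem~\ref{thm:hardness}]
Let \(\Gamma\) have \(N\) vertices, where \(N\) is large and \(a<N\).  Put
\(M=N^{10}\) and \(k=N-a\).  Replace each vertex \(u\) by a clique of order
\(M\) with a distinguished vertex \(p_u\).  Replace each edge \(uv\) by \(N^3\)
internally disjoint paths of length \(N^4\) from \(p_u\) to \(p_v\).  Together
these paths have conductance \(1/N\).  Add a separate clique of order
\(N^{12}\) containing a vertex \(z\), and call the resulting graph \(G\).

Suppose first that \(\alpha(\Gamma)\ge a\).  Let \(C\) be a vertex cover of
size \(k\), and let \(H\) join \(z\) to \(p_u\) for each \(u\in C\).  Let \(f\)
be a function with \(f(z)=0\), let \(\mathcal E\) be its energy in \(G+H\), and
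put \(b_u=f(p_u)\).  Each vertex outside \(C\) has three neighbors in \(C\).
Using \((b_v-b_u)^2\ge(1-N^{-1/2})b_v^2-N^{1/2}b_u^2\), we obtain
\[
 \mathcal E\ge\sum_{u\in C}b_u^2+\frac1N\sum_{uv\in E(\Gamma)}(b_u-b_v)^2
 \ge\frac{3-o(1)}N\sum_ub_u^2.
\]
The sum of \(f^2\) over all the cliques is at most
\((1+1/N)M\sum_ub_u^2+(N+1)\mathcal E\).  On a path starting at \(p_u\), the sum
of \(f^2\) is at most \(2N^4b_u^2\) plus \(2N^8\) times the energy of the path.
Hence
\[
 \sum_xf(x)^2\le(1+o(1))M\sum_ub_u^2+O(N^8)\,\mathcal E
 \le(1+o(1))\frac{MN}{3}\,\mathcal E.
\]
By the Courant--Fischer theorem, \(\OPT\ge(3-o(1))/(MN)\).

Now suppose that \(\alpha(\Gamma)\le(1-\gamma)a\), and let \(H\) be any graph
with at most \(k\) edges.  On each of the paths, choose a longest subpath whose
interior contains no endpoint of an edge of \(H\).  With at most \(2k\)
exceptions this is the whole path, and its length is always at least
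\(N^4/(2k+1)\).  Deleting the edges and interiors of these subpaths splits
\(G\) into \(N+1\) pieces, one for each clique.  After \(H\) is added, at least
\(N-k=a\) pieces remain disconnected from \(z\).  Let \(U\) be the
corresponding set of vertices of \(\Gamma\).  It spans at least
\(|U|-\alpha(\Gamma)\ge\gamma|U|\) edges, so at most \((3-2\gamma)|U|\) edges
leave it.

Let \(f\) equal \(1\) on the pieces indexed by \(U\) and \(0\) on the other
pieces, and extend it linearly along the deleted subpaths.  The edges of \(H\)
contribute no energy, so the energy of \(f\) in \(G+H\) is at most
\((3-2\gamma)|U|/N+O(N^{-2})\).  Because of the large clique, \(f\) has mean
\(o(1)\), and so \(\Var(f)\ge(1-o(1))M|U|\).  Thus
\(\OPT\le(3-2\gamma+o(1))/(MN)\).  Any \(c'\) with \(1-2\gamma/3<c'<1\)
separates the two cases.
\end{proof}

\end{document}
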